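# Distances near integers: an exponent independent of the dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $N_d(X,\delta)$ be the largest number of points in a ball of radius $X$ in $\mathbb R^d$ whose pairwise distances are all at least $\delta$ away from the integers. Erdős and Sárközy asked how rapidly this quantity grows with $d$. The best known upper bounds have exponent $(d-1)/2$ or $d/2$. We prove that $N_d(X,\delta)\ll X^{2+\varepsilon}$ in every dimension, so the exponent stays bounded. We also prove that $N_3(X,\delta)\ll X(\log X)^{O_\delta(1)}$, which determines the exponent in dimension three.

## 1. Introduction

For $0<\delta<1/2$, let $N_d(X,\delta)$ be the largest size of a set $A\subset B(0,X)\subset\mathbb R^d$ such that
$$\operatorname{dist}(|x-y|,\mathbb Z)\ge\delta\qquad\text{for all distinct }x,y\in A.$$

**Previous results.** The planar problem is due to Erdős. Sárközy [Sa] proved $N_2(X,\delta)\gg X^{1/2-\varepsilon}$ for $\delta\le\delta(\varepsilon)$, and Konyagin [Ko] proved $N_2(X,\delta)\ll_\delta X^{1/2}$.

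Erdős and Sárközy [ES] asked how rapidly $N_d(X,\delta)$ increases as $d\to\infty$, and whether $N_d(X,\delta)/X\to\infty$ for some $d$ and $\delta$. The best results so far are those of Goenka and Moore [GM]. Their lower bounds are $N_3\gg X^{1-\varepsilon}$ for $\delta\le\delta(\varepsilon)$, and $N_d\gg X$ for $d\ge4$ and small $\delta$. Their upper bounds are
$$N_d(X,\delta)\ll_{d,\delta}\begin{cases}X^{d/2},& d\equiv3\pmod 4,\\ X^{(d-1)/2}\log X,& d\equiv 0\pmod 4,\\ X^{(d-1)/2},&\text{otherwise.}\end{cases}$$

**New results.**

**Theorem 1.** *For every $d$, $\delta$ and $\varepsilon>0$ there is $C$ such that $N_d(X,\delta)\le CX^{2+\varepsilon}$ for all $X\ge1$.*

**Theorem 2.** *For every $\delta$ there is $C$ such that $N_3(X,\delta)\le CX(\log X)^C$ for all $X\ge3$.*

Put $\alpha_d=\sup_\delta\limsup_{X\to\infty}\log N_d(X,\delta)/\log X$. With the lower bounds of [GM], we obtain
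$$\alpha_3=1,\qquad 1\le\alpha_d\le2\quad\text{for all }d\ge4.$$
This answers the first question of Erdős and Sárközy in the sense that the exponent is bounded as $d\to\infty$. The bounds are new for $d=3$ and for all $d\ge6$. We do not decide whether $N_d/X$ can tend to infinity.

**Method.** Iosevich, Jorati and Łaba [IJL] convert a point set into a measure of controlled energy. They then use an $L^2$-Sobolev bound for a Radon transform to count incidences with thin neighbourhoods of surfaces. For spheres this leads to thresholds that grow linearly with $d$.

Like them, we pass from points to measures. One step of our proof is an analogous energy estimate for the family of all hyperplanes, where the threshold is $1$ in every dimension. It produces a coordinate in which the set is spread out at almost every scale. Using this coordinate, we show that few polynomials $f$ have $e^{2\pi if}$ correlating with the measure. On the other hand, avoiding the integers produces many such polynomials, namely the Taylor polynomials of sums of distance functions.

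The one deep external input is Ren's radial projection theorem [Re], which builds on work of Orponen, Shmerkin and Wang [OSW]. We also borrow three classical ideas: high moments as in Vinogradov's method, the energy increment from regularity lemmas, and the scale-by-scale rigidity of the Erdős–Kahane argument.

Write $e(t)=e^{2\pi it}$. Fix $n_0=n_0(\delta)$ such that the Fejér kernel of order $n_0$ is at most $1/2$ when $\operatorname{dist}(t,\mathbb Z)\ge\delta$. For such $t$,
$$\operatorname{Re}\sum_{1\le n<n_0}(1-n/n_0)\,e(nt)\le-\tfrac14.\tag{1}$$

## 2. Proof of Theorem 2

Let $A\subset\mathbb R^3$ be admissible, with $N$ points. The sums below run over $r=|x-y|\in[\delta,2X]$, for ordered pairs of distinct points. Integrating $|\sum_{x\in A}e(\rho\,\omega\cdot x)|^2$ over $\omega\in S^2$ gives
$$\sum\frac{\sin 2\pi\rho r}{r}\ge-2\pi\rho N\qquad(\rho>0).$$
Let $\varepsilon=1/\log X$. Put $\rho=n+u/2\pi$, and average over $u>0$ with density $u^{\varepsilon-1}e^{-u}/\Gamma(\varepsilon)$. This gives
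$$\sum\frac1r\operatorname{Im}\big[e(nr)(1-ir)^{-\varepsilon}\big]\ge-(2\pi n+1)N.\tag{2}$$

By (1), for a small $b=b(\delta)>0$ the polynomial $p(z)=1+b\sum_{1\le n<n_0}(1-n/n_0)z^n$ satisfies $|p(e(r))|\le1-b/8$ for all our $r$. Write $p^j=1+\sum_{n\ge1}c_nz^n$, and note that $c_n\ge0$. Multiplying (2) by $c_n$ and summing over $n$, we obtain
$$\sum\frac{(1+r^2)^{-\varepsilon/2}}r\Big(\sin(\varepsilon\arctan r)-(1-b/8)^j\Big)\le C_\delta^{\,j}N.$$
For some $j=O_\delta(\log(2/\varepsilon))$, every bracket is $\gg_\delta\varepsilon$. Also $(1+r^2)^{-\varepsilon/2}\gg1$. Hence $N(N-1)\varepsilon/X\ll_\delta\varepsilon^{-O_\delta(1)}N$, which proves the theorem. ∎

## 3. Two geometric lemmas

From now on $\lambda\to\infty$ along a sequence, and $L=\log\lambda$. Sets and measures may depend on $\lambda$, while constants and exponents do not. We write $Y\lesssim Z$ for $Y\le CZ$, and $Y\lessapprox Z$ for $Y\le\lambda^{o(1)}Z$. The $v$-neighbourhood of a set $F$ is denoted $F^{(v)}$.

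**Lemma 3.** *Fix $m$, $\eta>0$ and a bounded region of $\mathbb R^n$. Let $p$ be a polynomial of degree at most $m$ whose largest coefficient has modulus $1$. For large $\lambda$, the part of the region where $|p|\le\lambda^{-\eta}$ is a union of $O(1)$ sets $Y$ with the following property. For some $h\in\{2\eta4^{-j}:1\le j\le m\}$, the intersection of $Y$ with any ball of radius $O(\lambda^{-h})$ lies within $O(\lambda^{-3h/2})$ of a hyperplane.*

*Proof.* At every point some derivative of $p$ has modulus $\gtrsim1$. Take the least $j$ such that a derivative of order $j$ exceeds $\lambda^{-\eta4^{-j}}$ in modulus. Then $j\ge1$. With $h=2\eta4^{-j}$, some derivative $g$ of order $j-1$ satisfies $|g|\le\lambda^{-2h}$ and $|\nabla g|\ge\lambda^{-h/2}$ at that point.

Group the points according to $j$ and $g$. If $x,x'$ are in the same group and $|x-x'|\lesssim\lambda^{-h}$, Taylor's formula gives $|\nabla g(x)\cdot(x'-x)|\lesssim\lambda^{-2h}$. ∎

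We use the following case of [Re, Theorem 1.13], namely $k=2$ and $\varepsilon=1$ with no concentrated plates.

**Ren's theorem.** *Let $n\ge3$ and $1<s'<s\le2$. There are $N$ and $K_0$ with the following property. Let $\mu_1,\mu_2$ be measures of mass at most $1$ in the unit ball of $\mathbb R^n$, with supports at distance $\sim1$ and with $\mu_i(B(x,v))\le v^s$. Let $K\ge K_0$ and $v_0\le1$, and suppose that $(\mu_1+\mu_2)(F^{(v_0)})<1/K$ for every $2$-plane $F$. Then there is a set $Z$ with $(\mu_1\times\mu_2)(Z)\lesssim1/K$ such that, for every $x\in\operatorname{supp}\mu_1$ and every $v$-tube $\mathcal T$ through $x$,*
$$\mu_2\{y\in\mathcal T:(x,y)\notin Z\}\lesssim(K/v_0)^Nv^{s'}.$$

The next lemma says that typical hyperplanes contain no heavy flats of codimension two. See [BOZ] for related results. We parametrize hyperplanes as $H=\{\omega\cdot x=c\}$ with $|\omega|=1$, and put $dH=d\omega\,dc$.

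**Lemma 4.** *Let $n\ge2$, $s>1$ and $\sigma>0$. There is $\varepsilon_1>0$ such that the following holds for small $\rho$. Let $\mu$ be a probability measure on the unit ball of $\mathbb R^n$ with*
$$\mu(B(x,v))\le\rho^{-\varepsilon_1}v^s,\qquad\mu(H^{(v)})\le\rho^{-\varepsilon_1}v^\sigma$$
*for all $v\ge\rho$, all $x$ and all hyperplanes $H$. Let $m(H)$ be the supremum of $\mu(F^{(\rho)})$ over the $(n-2)$-planes $F\subset H$. Then $\int m(H)\,dH\le\rho^{1+\varepsilon_1}$.*

*Proof.* In this proof $\lessapprox$ hides factors $\rho^{-o(1)}$. We may assume $s\le2$ and $\sigma\le1$. If the lemma fails, there is a sequence $\rho\to0$ and measures of bounded mass and bounded support with
$$\mu(B(x,v))\lessapprox v^s,\qquad\mu(H^{(v)})\lessapprox v^\sigma,\qquad\int m\,dH\gtrapprox\rho.\tag{3}$$
We show by induction on $n$, for all $s>1$, that (3) is impossible. After mollifying and doubling $\rho$, the first two bounds hold for all $v>0$. For $n=2$ we have $m\lessapprox\rho^s$, a contradiction.

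Let $n\ge3$ and fix $s'\in(1,s)$. We claim that for any $\vartheta=\rho^{o(1)}$ there are $b=\rho^{o(1)}$ and a set $Z$ with $(\mu\times\mu)(Z)\le\vartheta$, containing all pairs at distance at most $b$, such that
$$\mu\{y\in\mathcal T:(x,y)\notin Z\}\lessapprox v^{s'}\tag{4}$$
for every $x\in\operatorname{supp}\mu$ and every $v$-tube $\mathcal T$ through $x$.

To see this, choose $b$ so that the pairs at distance at most $10nb$ have measure at most $\vartheta/2$, and put them in $Z$. The other pairs lie in $\rho^{-o(1)}$ products of well-separated $b$-cubes. Rescale each such pair of cubes to distance $\sim1$. Multiply the two restricted measures by a factor $\rho^{o(1)}$ to make the Frostman constants at most $1$. Now apply Ren's theorem, choosing first $K=\rho^{-o(1)}$ large enough and then $v_0=\rho^{o(1)}$ small enough. The second bound in (3) supplies the hypothesis on $2$-planes. This proves the claim.

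Choose flats $F(H)\subset H$ attaining at least half of $m(H)$. By Cauchy–Schwarz,
$$\iiint\mathbf 1\big[x,y\in F(H)^{(\rho)}\big]\,dH\,d\mu(x)\,d\mu(y)\gtrapprox\rho^2.$$
For fixed $x,y$ the integral in $H$ is $\lesssim\rho^2/|x-y|$. Since $\iint|x-y|^{-s'}d\mu\,d\mu\lessapprox1$, Hölder's inequality shows that $Z$ contributes at most half of the total, if $\vartheta=\rho^{o(1)}$ is small enough.

Let $\mu_x$ be the restriction of $\mu$ to $\{y:(x,y)\notin Z\}$. Given $x$ and $\omega$, only an interval of offsets $c$ of length $2\rho$ contributes. So for some $x$,
$$\int_{S^{n-1}}\sup_F\mu_x(F^{(2\rho)})\,d\omega\gtrapprox\rho,$$
where $F$ runs over the $(n-2)$-planes through $x$ orthogonal to $\omega$.

Move $x$ to the origin. By pigeonholing and symmetry we may restrict $\mu_x$ to the cone $\{y_n\ge\max_i|y_i|\}$. Push it forward by $y\mapsto y/y_n$ to the plane $\{y_n=1\}\cong\mathbb R^{n-1}$.

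Balls pull back into tubes and slabs into slabs. By (4), the image measure therefore satisfies the first two bounds of (3) with exponents $s'$ and $\sigma$. The relevant part of $F^{(2\rho)}$ maps into an $O(\rho/b)$-neighbourhood of $F\cap\{y_n=1\}$. Finally, for hyperplanes $\omega^\perp\cap\{y_n=1\}$ that meet a bounded region, $d\omega$ is comparable to $dH$. Thus (3) holds in dimension $n-1$ at scale $C\rho/b$, a contradiction. ∎

## 4. Reduction of Theorem 1 to three propositions

Suppose that Theorem 1 fails. After scaling, there are $\varepsilon_0>0$ and sets $A\subset[0,1)^d$ with $|A|\ge\lambda^{2+\varepsilon_0}$ and
$$\operatorname{dist}(\lambda|x-y|,\mathbb Z)\ge\delta\qquad(x\ne y).$$
In particular, $A$ is $\delta/\lambda$-separated. We pass to subsequences freely.

### 4.1. Two subsets of $A$

A *cube of depth* $t\in[0,1]$ is a dyadic cube with side in $[\lambda^{-t},2\lambda^{-t})$. A set $Z\subset A$ is *uniform* with *profile* $\varphi_Z$ if every cube of depth $t$ that meets $Z$ contains a proportion $\lambda^{-\varphi_Z(t)+o(1)}$ of $Z$, uniformly in $t$ and in the cube. The profile is nondecreasing and $d$-Lipschitz.

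Along a subsequence, every nonempty subset of $A$ has a uniform subset of relative size $\lambda^{-o(1)}$. This is standard: pigeonhole the branching numbers from the bottom up at depths $j/N$, with $N\to\infty$ slowly, and apply Arzelà–Ascoli.

**Lemma 5.** *There are integers $2\le\ell<k\le d$, affine planes $\Pi_P\subset\Pi_B$ of dimensions $\ell$ and $k$, uniform sets $P\subset B\subset A$, a number $u\in(0,1]$, and a set $G_*\subset(0,u)$ of positive measure, such that the following hold for $Z\in\{P,B\}$ and $t\in G_*$.*

*(a) $Z$ lies within $O(\lambda^{-u})$ of $\Pi_Z$, and $\varphi_Z'(t)>1$.*

*(b) There are $\sigma>0$ and a function $\chi$ with $\chi(h)\to0$ as $h\to0$, with the following property. Let $0\le h\le h'$ be small, let $Q$ be a cube of depth $t+h$ meeting $Z$, and let $H$ be a hyperplane of $\Pi_Z$. Then the proportion of $Z\cap Q$ within $O(\lambda^{-t-h'})$ of $H$ is*
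$$\lessapprox\lambda^{-\sigma(h'-h)+\chi(h')h'}.$$

*Proof.* A *$j$-piece* is a uniform set $Z\subset A$, defined along a subsequence, together with a number $u\in(0,1]$ such that $Z$ lies within $O(\lambda^{-u})$ of a $j$-plane. Its profile has slope at most $j$ on $(0,u)$. Put
$$G_s(Z)=\{t\in(0,u):\varphi_Z'(t)>s\}.$$

Let $k$ be minimal such that some $k$-piece $B$ has $|G_2(B)|>0$. Such a $k$ exists, since a large uniform subset of $A$ is a $d$-piece with $u=1$ and $\varphi(1)>2$. Fix $B$ and put $G=G_2(B)$. Let $\ell$ be minimal such that some $\ell$-piece $P\subset B$ has $|G_1(P)\cap G|>0$. Clearly $\ell\ge2$.

To see that $\ell<k$, let $t\in G$ be a density point of $G$, and let $h$ be small. Cut a cube of depth $t$ meeting $B$ into $O(\lambda^h)$ slabs of width $\lambda^{-t-h}$, orthogonal to a direction in $\Pi_B$. One slab contains a proportion $\gtrsim\lambda^{-h}$ of the points of $B$ in the cube. A large uniform subset of these points is a $(k-1)$-piece with $u=t+h$. Its profile increases on $[t,t+h]$ by at least $(\varphi_B'(t)-1)h-o(h)$. Since $\varphi'_B(t)-1>1$, its slope exceeds $1$ on a subset of $G$ of positive measure.

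Let $u$ be the smaller of the numbers attached to $B$ and $P$. Project the plane of $P$ orthogonally into $\Pi_B$, and enlarge it there to dimension $\ell$ if necessary. Let $G_*$ be the set of density points of $G$ in $G_1(P)\cap G$. Then (a) holds.

For (b), put $s=2$ if $Z=B$, and $s=1$ if $Z=P$. Suppose the proportion is at least $\lambda^{-\beta}$ along a subsequence. A large uniform subset of the points in question is a piece of smaller dimension, with $u=t+h'$. By minimality, its slope is at most $s$ almost everywhere on $G\cap(0,t+h')$. Counting its cubes of depth $t+h'$ gives
$$\varphi_Z(t+h')-\varphi_Z(t+h)-\beta\le s(h'-h)+d\,\big|[t,t+h']\setminus G\big|.$$
This proves (b) with $\sigma=\varphi_Z'(t)-s$. ∎

### 4.2. Parameters and coordinates

Fix a density point $t_*\in G_*$ of $G_*$, and put $a=u-t_*$. Fix $0<\theta\le a/8$ so small that the bound in Lemma 5(b), for $Z=B$, $t=t_*$ and $(h,h')=(\theta,2\theta)$, is at most $\lambda^{-\beta}$ for some $\beta>0$. Put
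$$C_0=(3/a)^d,\qquad c_0=\frac{\beta}{2d}\Big(\frac\theta d\Big)^d,$$
and fix an integer $R>\max(2,12C_0/c_0)$.

Only now do we choose $r>0$. We require that $t_*-r\in G_*$, and that $T=R^Rr$ is small enough for
$$T\le\theta,\qquad C_0T\le c_0/4,\qquad\psi(v)-v\ge\tfrac12(\psi'(0)-1)v\quad(0\le v\le T),\tag{5}$$
where $\psi(v)=\varphi_P(t_*+v)-\varphi_P(t_*)$. Put
$$M=\lceil4/r\rceil,\qquad D=M^d,\qquad q=r^{1-\ell}.$$

Pick $x_0\in P$. Let $P_*$ be the part of $P$ in the cube of depth $t_*$ containing $x_0$. Let $B_*$ be the part of $B$ in the cube of depth $t_*-r$ containing $x_0$.

Dilate by $\lambda^{t_*-r}$. Choose orthonormal coordinates with $\Pi_P=\mathbb R^\ell$, with $\Pi_B=\mathbb R^k$, and with the origin at the point of $\Pi_P$ nearest to $x_0$. We keep the old depth labels, so a cube of depth $t_*+h$ now has side about $\lambda^{-r-h}$. The points of $P_*$ satisfy
$$|x_i|\lesssim\lambda^{-r}\quad(i\le\ell),\qquad|x_i|\lesssim\lambda^{-a}\quad(i>\ell).\tag{6}$$
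The set $B_*$ is bounded and lies within $O(\lambda^{-a})$ of $\mathbb R^k$. Distinct points satisfy $\operatorname{dist}(\Lambda|x-y|,\mathbb Z)\ge\delta$, where $\Lambda=\lambda^{1-t_*+r}\in[\lambda^a,\lambda]$.

### 4.3. Norms on polynomials

Let $\mathcal P$ be the $D$-dimensional space of real polynomials on $\mathbb R^d$ of degree less than $M$ in each variable. Let $\|f\|$ be the Euclidean norm of the coefficient vector. For $E\subset P_*$ define
$$|f|_E=\max\Big(\sup_E|f|,\ \lambda^{-2}\|f\|\Big),\qquad\mathcal B_E=\{f:|f|_E\le1\},\qquad V(E)=\log\frac{\operatorname{vol}\mathcal B_\emptyset}{\operatorname{vol}\mathcal B_E}.$$
Then $V$ is increasing in $E$, and $0\le V(E)\le3DL$. For a family $S$ in $\mathcal P$, let $\mathcal E(S,E)$ be the logarithm of the least number of translates of $\mathcal B_E$ that cover $S$.

By John's theorem, $|\cdot|_E$ is comparable to a Euclidean norm, with constants depending only on $D$. Take a basis $h_1,\dots,h_D$ that is orthonormal for this Euclidean norm and orthogonal for $\|\cdot\|$. Write $\lambda^{-2}\|h_i\|=e^{-b_i}$. Then
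$$-O(1)\le b_i\le2L+O(1),\qquad V(E)=\sum_ib_i+O(1).\tag{7}$$

Suppose that $|x_1-z|\lesssim\lambda^{-\tau}$ on $E\neq\emptyset$, where $0<\tau\le1$. Consider the monomials $(x_1-z)^{\alpha_1}x_2^{\alpha_2}\cdots x_d^{\alpha_d}$ with
$$\tau\alpha_1+r\sum_{2\le i\le\ell}\alpha_i+a\sum_{i>\ell}\alpha_i\ge2.$$
By (6), $|f|_E\lesssim\lambda^{-2}\|f\|$ on their span. This span has codimension at most $C_0q/\tau$. By the min–max principle,
$$\text{all but at most }C_0q/\tau\text{ of the }b_i\text{ are }O(1),\qquad V(E)\le3C_0qL/\tau.\tag{8}$$

### 4.4. The three propositions

**Proposition 6 (a good coordinate).** *After a rotation of $\mathbb R^\ell$, there are $\varepsilon>0$ and a set $\Omega\subset P_*$ whose normalized counting measure $\mu$ has the following properties.*

*(i) $\mu\{x_1\in J\}\lessapprox\lambda^{r-T}$ for every interval $J$ of length $\lambda^{-T}$.*

*(ii) Let $r\le\tau\le T/2$, and let $E\subset\Omega$ and $z\in\mathbb R$ satisfy*
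$$|x_1-z|\lesssim\lambda^{-\tau}\text{ on }E,\qquad\mu(E)\ge\lambda^{r-\tau-\varepsilon}.\tag{9}$$
*Then every $p=\sum_\alpha p_\alpha(x_1-z)^{\alpha_1}x_2^{\alpha_2}\cdots x_\ell^{\alpha_\ell}$ in $\mathcal P$ satisfies*
$$\sup_E|p|\ge\lambda^{-\theta}\max_\alpha|p_\alpha|\,\lambda^{-\tau\alpha_1-r(\alpha_2+\dots+\alpha_\ell)}.$$

Fix such a measure $\mu$. We may decrease $\varepsilon$ so that $\varepsilon\le c_0/4$.

**Proposition 7 (few polynomials correlate).** *Fix $c>0$. Let $S$ be a finite family in $\mathcal P$ with a probability measure $\pi$. Suppose that $\|f\|\le\lambda^{3/2}$ and $|\int e(f)\,d\mu|\ge c$ for all $f\in S$. Then there are $S'\subset S$ with $\pi(S')\ge c/5$, a number $z$, and nested sets $E_\tau\subset\Omega$ for $r\le\tau\le T$, which satisfy (9) and*
$$\mathcal E(S',E_\tau)\le V(E_\tau)-\int_\tau^T\big(V(E_t)-C_0qL\big)\frac{dt}t+\varepsilon L.$$

**Proposition 8 (many polynomials correlate).** *For some constant $c>0$ there is a family $(S,\pi)$ as in Proposition 7 with the following property. If $\pi(S')\ge c/5$, $r\le\tau\le T/2$, and $E$ satisfies (9), then $\mathcal E(S',E)\ge c_0qL/\tau$.*

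*Proof of Theorem 1.* Apply Proposition 7 to the family of Proposition 8. Put $v(\tau)=\tau V(E_\tau)/(qL)$, so that $0\le v\le3C_0$ by (8). For $r\le\tau\le T/2$ the two propositions give
$$c_0\le v(\tau)-\tau\int_\tau^Tv(t)\frac{dt}{t^2}+C_0\tau\log\frac T\tau+\varepsilon.$$
By (5), the last two terms sum to at most $c_0/2$.

Let $m_j$ be the infimum of $v$ on $[r,TR^{-j}]$, for $0\le j\le R$. For $\tau\le TR^{-j-1}$, restrict the integral to $[\tau,R\tau]$. This gives
$$m_{j+1}\ge c_0/2+(1-1/R)m_j\ge m_j+c_0/4.$$
Hence $m_R\ge Rc_0/4>3C_0$, a contradiction. ∎

## 5. Proof of Proposition 6

Let $\mu_0$ be normalized counting measure on $P_*$. Put $\xi=\lambda^r(x_1,\dots,x_\ell)$ and $T'=T-r$. Call a cube of depth $t_*+h$ an *$h$-cube*. Its side in the variable $\xi$ is about $\lambda^{-h}$.

**Incidences with slabs.** For $x\in P_*$ in an $h$-cube $Q$, and $\omega\in S^{\ell-1}$, let
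$$I_h(x,\omega)=\frac{\mu_0\{x'\in Q:|\omega\cdot(\xi-\xi')|\le\lambda^{-T'}\}}{\mu_0(Q)}.$$
We bound its average by the $1$-energy. This is the spatial form of the $L^2$-Sobolev estimate for the hyperplane Radon transform, as in Kaufman's proof of the projection theorem. By (6) and uniformity,
$$\int I_h(x,\omega)\,d\omega\lesssim\frac1{\mu_0(Q)}\int_Q\min\Big(1,\frac{\lambda^{-T'}}{|\xi-\xi'|}\Big)d\mu_0(x')\lessapprox\max_{h\le v\le T'}\lambda^{-T'+v-\psi(v)+\psi(h)}.\tag{10}$$
For $h=0$ the maximum is $\lambda^{-T'}$, by (5). As $h\to0$, it is at most $\lambda^{-T'+h+o(h)}$. For this, use differentiability of $\psi$ at $0$ when $v\le4h$, and (5) when $v\ge4h$.

**Heavy flats.** Let $\eta>0$ be small, and let $\mathcal H=\{2\eta4^{-j}:1\le j\le dM\}$. For $h\in\mathcal H$ put $h'=3h/2$. For a hyperplane $H\subset\mathbb R^\ell$ define
$$m_h(H)=\sum_{h\text{-cubes }Q}\ \sup_{F\subset H}\mu_0\{x\in Q:\operatorname{dist}(\xi,F)\le C\lambda^{-h'}\}.$$
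Here $F$ runs over $(\ell-2)$-planes and $C$ is a large constant.

Let $\varepsilon_1$ be given by Lemma 4 for $s=\psi'(0)$ and the exponent $\sigma$ of $P$ at $t_*$. If $\eta$ is small, uniformity and Lemma 5(b) show that Lemma 4 applies in each rescaled $h$-cube, with $\rho\approx\lambda^{-h/2}$. With $\gamma=\varepsilon_1/8$, scaling back and summing gives
$$\int m_h(H)\,dH\lesssim\lambda^{-h'-4\gamma h}.\tag{11}$$

**Choice of $\Omega$.** Take $\eta$ small and apply Markov's inequality to (10) and (11). We find a direction $\omega$, which we rotate to the first axis, such that for all $h\in\mathcal H$:

- $\int m_h(\{\xi_1=c\})\,dc\le\lambda^{-h'-3\gamma h}$;
- outside a set of $\mu_0$-measure $o(1)$, we have $I_0\lessapprox\lambda^{-T'}$ and $I_{h'}\le\lambda^{-T'+h'+\gamma h}$.

Delete the exceptional set. The remaining points over any $\xi_1$-interval of length $\lambda^{-T'}$ have mass $\lessapprox\lambda^{-T'}$.

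Partition the $\xi_1$-axis into intervals $J$ of this length. Call $J$ *good* if it contains a point $c$ with $m_h(\{\xi_1=c\})\le\lambda^{-h'-2\gamma h}$ for all $h\in\mathcal H$. The other intervals have total length at most $\sum_h\lambda^{-\gamma h}$, so the remaining points over them have mass $o(1)$. Delete these points too, and let $\Omega$ be what is left. Then (i) holds.

**Proof of (ii).** Let $J$ be good, with its point $c$. Let $g(\xi_2,\dots,\xi_\ell)$ have degree at most $dM$ and largest coefficient of modulus $1$. Take one of the sets $Y$ that Lemma 3 gives for $g$, with its number $h$.

Within an $h$-cube, the points of $\Omega$ over $J\times Y$ lie within $O(\lambda^{-h'})$ of an $(\ell-2)$-plane in $\{\xi_1=c\}$. So do the $h'$-cubes $Q'$ that contain them. Each such $Q'$ contributes mass at most $\mu_0(Q')\lambda^{-T'+h'+\gamma h}$ over $J$. Since $J$ is good, the total is at most $\lambda^{-T'-\gamma h}$. Thus, for all small $\varepsilon>0$,
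$$\mu\{\xi_1\in J,\ |g|\le\lambda^{-\eta}\}\le\lambda^{-T'-3\varepsilon}.\tag{12}$$
Choose $\eta$ and then $\varepsilon$ so that also $2\varepsilon M+\eta<T/2$.

Now let $E$ satisfy (9). Call $J$ *rich* if $E$ has mass at least $\lambda^{-T'-2\varepsilon}$ over $J$. The other intervals carry only $O(\lambda^{r-\tau-2\varepsilon})$ of the mass of $E$. By (i), the rich intervals therefore have total length $\gtrapprox\lambda^{r-\tau-\varepsilon}$. In the bounded variable $w=\lambda^\tau(x_1-z)$, we can thus find $M$ rich intervals whose centres $w_i$ are $\lambda^{-2\varepsilon}$-separated.

Write $p$ in the variables $(w,\xi_2,\dots,\xi_\ell)$, and normalize its largest coefficient to have modulus $1$. By Lagrange interpolation, some $p(w_i,\cdot)$ has a coefficient of modulus $\gtrsim\lambda^{-2\varepsilon M}$. By (12), some point of $E$ over that interval has
$$|p(w_i,\xi_2,\dots,\xi_\ell)|\gtrsim\lambda^{-2\varepsilon M-\eta}.$$
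At this point $|w-w_i|\le\lambda^{\tau-T}\le\lambda^{-T/2}$. So $|p|\gtrsim\lambda^{-2\varepsilon M-\eta}$ there, which exceeds $\lambda^{-\theta}$. ∎

## 6. Proof of Proposition 7

We choose constants in the following order: $\eta$ small, $\kappa$ small, an integer $K$ large, $\zeta$ small, and $\Gamma$ large. In Steps 1–5, implied constants may depend on $\kappa$ and the earlier parameters, but not on $K$, $\zeta$ or $\Gamma$.

The values of $x_1$ on $\Omega$ lie in an interval of length $\rho_0\approx\lambda^{-r}$. Divide it into $K^n$ equal intervals, of length $\rho_n=\lambda^{-\tau_n}$. Let $\mathcal D_n$ be the resulting partition of $\Omega$. We use $0\le n\le n_*$, where $n_*$ is the last index with $\tau_{n_*}\le T$. Then
$$\tau_{n+1}-\tau_n=\frac{\log K}L,\qquad n_*\le\frac L{\log K}.$$
By Proposition 6(i), the atoms of $\mathcal D_n$ have mass $\lessapprox K^{-n}$.

### Step 1. Regular partitions

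For nonempty $E\subset\Omega$, define $U_E\in L^2(\pi)$ by $U_E(f)=\mu(E)^{-1}\int_Ee(f)\,d\mu$. For a partition $\mathcal F$ of $\Omega$, with Shannon entropy $\mathsf H(\mathcal F)$, put
$$\Psi(\mathcal F)=\mathsf H(\mathcal F)+\sum_{E\in\mathcal F}\mu(E)\big(\kappa V(E)-\Gamma\|U_E\|_{L^2(\pi)}^2\big).$$
The sum lies in $[-\Gamma,3\kappa DL]$. Neither of its two parts increases under refinement.

Let $\mathcal F_0$ minimize $\Psi$ among all partitions. Let $\mathcal F_{n+1}$ minimize $\Psi$ among the refinements of $\mathcal F_n\vee\mathcal D_{n+1}$. Then $\Psi(\mathcal F_{n+1})\le\Psi(\mathcal F_n)+\mathsf H(\mathcal D_{n+1}\mid\mathcal F_n)$, and so
$$\mathsf H(\mathcal F_n)\le\sum_{i<n}\mathsf H(\mathcal D_{i+1}\mid\mathcal F_i)+4\kappa DL\le n\log K+4\kappa DL.\tag{13}$$

Splitting an atom $E\in\mathcal F_n$ cannot decrease $\Psi$. We use this in two ways.

First, split off a subset $E'$ of relative mass $p$. The entropy rises by at most $\mu(E)\,p\log(e/p)$. Hence $V(E)-V(E')\le\kappa^{-1}\log(e/p)$. Since $\mathcal B_E\subset\mathcal B_{E'}$ are symmetric convex bodies, this volume bound implies
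$$|g|_E\le C_D(e/p)^{1/\kappa}|g|_{E'}\qquad(g\in\mathcal P).\tag{14}$$

Second, evaluation at a point of $E$ is a functional of norm at most $1$ for $|\cdot|_E$. So $E$ can be split into at most $C(D,\zeta)$ cells $E^i$, on each of which every $g\in\mathcal P$ oscillates by at most $\zeta|g|_E$. Put
$$\Delta_E(f)=\sum_i\frac{\mu(E^i)}{\mu(E)}\,|U_{E^i}(f)-U_E(f)|^2.$$
Minimality gives
$$\int\Delta_E\,d\pi\le\Gamma^{-1}\log C(D,\zeta).\tag{15}$$

### Step 2. A good chain of atoms

Choose $(x,f)$ according to $\mu\times\pi$, and let $E_n\in\mathcal F_n$ be the atom containing $x$. Call $n$ *concentrated* if at least half the mass of $E_n$ lies over an $x_1$-interval of length $2K^{-\eta}\rho_n$. Call $n$ *unstable for $f$* if $\Delta_{E_n}(f)>\zeta^2$. We claim that, with probability at least $c/5$, all of the following hold.

1. $|U_{E_n}(f)|\ge c/2$ for all $n$.
2. $\mu(E_n)\ge K^{-n}\lambda^{-2\eta}$ for all $n$.
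3. At most $\eta L/\log K$ indices $n<n_*$ are concentrated.
4. At most $\eta L/\log K$ indices $n<n_*$ are unstable for $f$.

For fixed $f$, the sequence $U_{E_n}(f)$ is a martingale bounded by $1$, and its mean has modulus at least $c$. Stop it when its modulus first falls below $c/2$. Optional stopping shows that the first event has probability at least $c/2$. It remains to show that each of the other events fails with probability at most $c/10$.

For the second event, the variable $\log(K^{-n}/\mu(E_n))$ is at least $-o(L)$. By (13), its mean is at most $4\kappa DL$. Apply Markov's inequality at level $\eta L$ for $O(1/\eta)$ indices, including $n_*$, with gaps at most $\eta L/\log K$. Monotonicity of $\mu(E_n)$ handles the indices in between. This suffices if $\kappa$ is small.

For the third event, (13) and $\mathsf H(\mathcal F_{n_*})\ge n_*\log K-o(L)$ give
$$\sum_{n<n_*}\big(\log K-\mathsf H(\mathcal D_{n+1}\mid\mathcal F_n)\big)\le5\kappa DL.$$
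If $K$ is large, the entropy of $\mathcal D_{n+1}$ on a concentrated atom is at most $(1-\eta/3)\log K$. So the expected number of concentrated indices is at most $15\kappa DL/(\eta\log K)$. Markov's inequality suffices if $\kappa$ is small.

For the fourth event, use (15) and Markov's inequality, with $\Gamma$ large. This proves the claim.

Fix $x$ such that the set $S'$ of those $f$ for which all four events hold has $\pi(S')\ge c/5$. Let $z$ be the first coordinate of $x$. For $\tau\in[r,T]$, put $E_\tau=E_n$, where $n$ is the last index with $\tau_n\le\tau$. These sets satisfy (9) if $3\eta\le\varepsilon$.

Set
$$W=K^M,\qquad\mathcal B_n'=\mathcal B_{E_{n+1}}\cap W\mathcal B_{E_n},\qquad\Phi_n=\log\frac{\operatorname{vol}\mathcal B_n'}{\operatorname{vol}\mathcal B_{E_n}}.$$

### Step 3. Rigidity

*Claim. Suppose that $n$ is stable for both $f,f'\in S'$, and that $g=f-f'\in\mathcal B_n'$. Then $|g|_{E_n}\le3$.*

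Write $E=E_n$. For $y\in E^i$ we have $|U_{E^i}(f)-e(g(y))U_{E^i}(f')|\le2\pi\zeta W$. By stability, the average over $y\in E$ of
$$|U_E(f)-e(g(y))U_E(f')|$$
is at most $9\zeta W$. Also $|U_E(f')|\ge c/2$. So on at least half of $E$, the value of $g$ is within $O(\zeta W)$ of one fixed coset of $\mathbb Z$.

Since $|g|\le W$ on $E$, there are a constant $b$ and a set $E'\subset E$ of relative mass at least $1/(10W)$ on which $|g-b|\lesssim\zeta W$. Moreover $\lambda^{-2}\|g-b\|=o(1)$. By (14),
$$|g-b|_E\lesssim W^{1/\kappa}\big(\zeta W+o(1)\big).$$
Thus $|g-b|_E\le1$ if $\zeta$ is small. Since $|g|\le1$ on $E_{n+1}$, we get $|b|\le2$. The claim follows.

### Step 4. A lower bound for $\Phi_n$

Take the basis $h_i$ and the numbers $b_i$ of §4.3 for $E=E_n$. For $1\le j\le M$, let $X_j$ be the span of those $h_i$ with $b_i\ge j\tau_{n+1}L$. Let $d_j=\dim X_j$. By (7) and (8),
$$DM\ge\sum_{j=1}^Md_j\ge\frac{V(E_n)}{\tau_{n+1}L}-\frac{C_0q}{\tau_n}-o(1).$$
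Consequently
$$J_n:=\int_{\tau_n}^{\tau_{n+1}}\big(V(E_n)-C_0qL\big)\frac{dt}t\le\log K\sum_jd_j+o(1).\tag{16}$$

Suppose that $n$ is not concentrated. Let $h\in X_j$ with $|h|_{E_n}=1$, so that $\lambda^{-2}\|h\|\lesssim\rho_{n+1}^j$. Expand
$$\rho_n^{-j}(x_1-z)^jh$$
in powers of $x_1-z$, and delete the terms divisible by $(x_1-z)^M$. Call the result $g\in\mathcal P$. It depends linearly on $h$.

We have $\lambda^{-2}\|g\|\lesssim K^{-j}$. On $E_n$, the deleted terms are $O(\lambda^2\rho_n^M)=o(1)$. On $E_{n+1}$ we have $|x_1-z|\le\rho_n/K$. Therefore
$$|g|_{E_{n+1}}\lesssim K^{-j}.$$

On the other hand, the set $E'=\{y\in E_n:|y_1-z|>K^{-\eta}\rho_n\}$ has at least half the mass of $E_n$. By (14), $|h|_{E'}\gtrsim1$. Since $\lambda^{-2}\|h\|=o(1)$, this means $\sup_{E'}|h|\gtrsim1$. Therefore
$$|g|_{E_n}\gtrsim K^{-\eta j}.$$

In particular, $h\mapsto g$ is injective. So $|g|_{E_n}\gtrsim K^{(1-\eta)j}|g|_{E_{n+1}}$ on a subspace of dimension $d_j$.

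Replace the two norms by comparable Euclidean norms and diagonalize them simultaneously. Let $\sigma_1,\dots,\sigma_D\gtrsim1$ be the resulting ratios. By min–max, at least $d_j$ of them are $\gtrsim K^{(1-\eta)j}$. Using (16),
$$\Phi_n=\sum_i\log\min(\sigma_i,W)+O(1)\ge(1-\eta)\log K\sum_jd_j-O(1)\ge J_n-\eta DM\log K-O(1).\tag{17}$$

### Step 5. Counting

Split $S'$ into at most $2^{n_*}$ classes $S''$, according to the set of unstable indices. If $\mathcal B'\subset\mathcal B$ are symmetric convex bodies, then $\mathcal B$ is covered by at most $5^D\operatorname{vol}\mathcal B/\operatorname{vol}\mathcal B'$ translates of $\frac12\mathcal B'$. So for every $n<n_*$,
$$\mathcal E(S'',E_n)\le\mathcal E(S'',E_{n+1})+V(E_n)-V(E_{n+1})+O(1).\tag{18}$$

If $n$ is stable for the class, cover $\mathcal B_{E_{n+1}}$ by translates of $\frac12\mathcal B_n'$ instead. By Step 3, the elements of $S''$ in each such translate are covered by $O(1)$ translates of $\mathcal B_{E_n}$. For stable $n$ we may therefore subtract $\Phi_n$ from the right side of (18).

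At the last index, $\mathcal E(S'',E_{n_*})\le V(E_{n_*})+O(1)$, because $S\subset\mathcal B_\emptyset$. At most $2\eta L/\log K$ indices are unstable or concentrated, and each of them has $J_n\le DM\log K+o(1)$. At all other indices use (17). Summing over the indices and then over the classes gives
$$\mathcal E(S',E_n)\le V(E_n)-\sum_{n\le i<n_*}J_i+3\eta DML+O(L/\log K).$$
The sum of the $J_i$ differs from the integral in the proposition by $o(L)$. The total error is at most $\varepsilon L$ if $\eta$ is small and $K$ is large. ∎

## 7. Proof of Proposition 8

### The family

Since $\varphi_B'(t_*-r)>0$, for each fixed $h>0$ only a proportion $o(1)$ of $B_*$ lies within $\lambda^{-h}$ of the origin. So we can discard some cubes of depth $t_*+\theta$, carrying a proportion $o(1)$ of $B_*$, in such a way that the rest are at distance at least $\lambda^{-o(1)}$ from the origin.

Let $\nu$ be normalized counting measure on the remaining points. For $|x|\lesssim\lambda^{-r}$ and $y$ within $O(\lambda^{-\theta})$ of $\operatorname{supp}\nu$, all derivatives of $|x-y|$ of any fixed order are $\lessapprox1$.

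The supports of $\mu$ and $\nu$ are disjoint. So (1) gives an integer $1\le n<n_0$ with
$$\Big|\iint e(n\Lambda|x-y|)\,d\mu(x)\,d\nu(y)\Big|\ge\frac1{4n_0}.$$
Let $\mathbf y=(y_1,\dots,y_{2D})$ have law $\nu^{2D}$, and put
$$F_{\mathbf y}(x)=n\Lambda\sum_{i=1}^{2D}(-1)^i|x-y_i|.$$
By Hölder's inequality,
$$\mathbb E_{\mathbf y}\int e(F_{\mathbf y})\,d\mu=\int\Big|\int e(n\Lambda|x-y|)\,d\nu(y)\Big|^{2D}d\mu(x)\ge(4n_0)^{-2D}=:3c.$$

Let $f_{\mathbf y}\in\mathcal P$ be the Taylor polynomial of $F_{\mathbf y}$ at $0$ of total degree less than $M$. Then $\|f_{\mathbf y}\|\lessapprox\Lambda\le\lambda$. Since $Mr\ge4$, we also have $F_{\mathbf y}-f_{\mathbf y}=o(1)$ on $\Omega$. Hence $|\int e(f_{\mathbf y})\,d\mu|\ge c$ with probability at least $c$.

Let $(S,\pi)$ be the family of the $f_{\mathbf y}$, conditioned on this event. A set $S'$ as in the proposition then corresponds to a set of tuples of probability at least $c^2/5$.

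### From norms to derivatives

Fix $\tau$, $z$ and $E$ satisfying (9). All estimates below are uniform in these choices. Let $\mathcal A$ be the set of $\alpha\in\mathbb Z_{\ge0}^\ell$ with $\alpha_1\le\theta/\tau$ and $\alpha_i\le\theta/(dr)$ for $i\ge2$. Then
$$(\theta/d)^d\,q/\tau\le|\mathcal A|\le D.$$
Put $\mathbf z=(z,0,\dots,0)$ and define
$$\gamma(y)=\Big(\partial_x^\alpha|x-y|\Big|_{x=\mathbf z}\Big)_{\alpha\in\mathcal A},\qquad\Sigma(\mathbf y)=\sum_i(-1)^i\gamma(y_i).$$

Suppose that $|f_{\mathbf y}-f_{\mathbf y'}|_E\le2$. Let $p$ be the restriction of $f_{\mathbf y}-f_{\mathbf y'}$ to $\mathbb R^\ell$, viewed as a polynomial in $x_1,\dots,x_\ell$. By (6) and $\Lambda\ge\lambda^a$, we have $\sup_E|p|\lessapprox\Lambda\lambda^{-a}$. Proposition 6(ii) then gives
$$|\partial^\alpha p(\mathbf z)|\lessapprox\Lambda\lambda^{-a+3\theta}\qquad(\alpha\in\mathcal A).$$
The Taylor errors in these derivatives are $\lessapprox\Lambda\lambda^{-3}$. Since $a\ge8\theta$, we conclude that
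$$|f_{\mathbf y}-f_{\mathbf y'}|_E\le2\quad\Longrightarrow\quad|\Sigma(\mathbf y)-\Sigma(\mathbf y')|\le\lambda^{-4\theta}.\tag{19}$$

### Nondegeneracy

No nonzero constant-coefficient operator $\mathcal Q(\partial_1,\dots,\partial_\ell)$ annihilates $|w|$ on $\mathbb R^k\setminus\{0\}$. Indeed, since $\ell<k$, such an operator would annihilate $(|w'|^2+h)^{1/2}$ on $\mathbb R^\ell$ for every $h>0$. Differentiating in $h$, it would annihilate $(|w'|^2+1)^{1/2-N}$ for all $N\ge 1$. For large $N$ this function is positive and integrable, so its Fourier transform is nonzero near the origin. This forces $\mathcal Q=0$.

For a unit vector $v\in\mathbb R^{\mathcal A}$ and $y\in\mathbb R^k$, we can write
$$\partial_{y_1}(v\cdot\gamma)(y)=R_v(y-\mathbf z)\,|y-\mathbf z|^{-N'}.$$
Here $N'$ is a fixed positive odd integer, and $R_v$ is a polynomial of bounded degree that depends linearly on $v$. We have just shown that $R_v\ne0$. By compactness, its largest coefficient is comparable to $1$.

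Let $\bar y$ denote the projection of $y$ to $\mathbb R^k$. Apply Lemma 3 with a small $\eta<r/4$, and then Lemma 5(b) for $B$ at $t=t_*-r$ with $h'=3h/2$. We obtain, uniformly in $v$,
$$\nu\{y:|R_v(\bar y-\mathbf z)|\le\lambda^{-r/4}\}=o(1).$$

In each cube $Q$ of depth $t_*+\theta$ that meets $\operatorname{supp}\nu$, fix a point $y_Q\in\operatorname{supp}\nu$. Let $\mathcal L_Q:\mathbb R^k\to\mathbb R^{\mathcal A}$ be the derivative of $\gamma$ at $\bar y_Q$ along $\mathbb R^k$. For $y\in B\cap Q$,
$$\gamma(y)=\gamma(\bar y_Q)+\mathcal L_Q(\bar y-\bar y_Q)+O(\lambda^{-2r-2\theta+o(1)}).\tag{20}$$
The derivative varies by $\lessapprox\lambda^{-r-\theta}$ across $Q$. So for every unit vector $v$, the cube $Q$ of a $\nu$-random point satisfies
$$|\mathcal L_Q^{\mathsf T}v|\ge\lambda^{-r/2}\tag{21}$$
with probability $1-o(1)$, uniformly in $v$.

### Anticoncentration

Let $Q_i$ be the cube containing $y_i$, and let $I=\lceil|\mathcal A|/k\rceil$. For $i\le I$, choose a unit vector $v_i$, depending only on $Q_1,\dots,Q_{i-1}$, that is orthogonal to the ranges of $\mathcal L_{Q_1},\dots,\mathcal L_{Q_{i-1}}$. This is possible because $k(i-1)<|\mathcal A|$. With probability $1-o(1)$, (21) holds for all the pairs $(Q_i,v_i)$. Call this event $\mathcal G$. It depends only on the cubes.

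Condition on cubes for which $\mathcal G$ holds, and on the points $y_j$ with $j>I$. The points $y_1,\dots,y_I$ are then independent and uniform in the sets $B\cap Q_i$.

Suppose that $\Sigma(\mathbf y)$ lies in a given ball of radius $\lambda^{-4\theta}$, and take the scalar product with $v_i$. By (20), the terms with $j<i$ are constant up to $O(\lambda^{-2r-2\theta+o(1)})$. So once the $y_j$ with $j>i$ are known, (20) and (21) confine $y_i$ to the $O(\lambda^{-r-2\theta})$-neighbourhood of a hyperplane of $\mathbb R^k$. By the choice of $\beta$ in §4.2, this has probability at most $\lambda^{-\beta}$.

Exposing $y_I,y_{I-1},\dots,y_1$ in turn, we obtain
$$\mathbb P\big(\mathcal G\text{ holds and }\Sigma(\mathbf y)\text{ lies in the ball}\big)\le\lambda^{-\beta I}.$$
By (19), each translate of $\mathcal B_E$ accounts for probability at most $\lambda^{-\beta I}$ within $\mathcal G$. The tuples corresponding to $S'$ have probability at least $c^2/5-o(1)$ within $\mathcal G$. Therefore
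$$\mathcal E(S',E)\ge\beta IL-O(1)\ge c_0qL/\tau.$$
This proves Proposition 8 and completes the proof of Theorem 1. ∎

## 8. Where the exponent 2 comes from

One unit of the exponent is needed for the Radon transform estimate (10) and for Lemma 4. The other is spent in Lemma 5, where we slice $B$ to obtain $\ell<k$. The slicing is needed because, for odd $k$, the function $|w|$ is annihilated by $\Delta^{(k+1)/2}$ away from the origin, so the nondegeneracy argument of §7 fails when $\ell=k$. We conjecture that $\alpha_d=1$ for all $d\ge3$.
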